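\documentclass{llncs}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\vote}{\mathsf{vote}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{new-claim}{Claim}
\newtheorem{pr}{Problem}
\newcommand{\inp}{\textsf{Input: }}
\newcommand{\find}{\textsf{Find: }}

\begin{document}
\title{Stable and popular matchings\\ in a near-linear number of rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
In a marriage instance, each of the $n$ vertices of a bipartite graph $G$ ranks its neighbors strictly. Stable matchings are found by rounds of proposals, and a max-size \emph{popular} matching is found by running the same process in an auxiliary graph. When the vertices carry out this process themselves, by exchanging short messages with their neighbors, it can take $\Theta(n^2)$ rounds.

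We show that $O(n\log^2 n)$ rounds suffice, deterministically and in every bipartite graph, to compute the men-optimal stable matching and a max-size popular matching. As a function of $n$, this is optimal up to the logarithmic factors. The algorithm makes no proposals. Instead, it holds the elections that define popularity, with the vote of a man counting slightly more than the vote of a woman. We prove that every approximate equilibrium of these elections rounds to the men-optimal stable matching. Unbiased elections give a second result: with $O(\log n)$ shared random bits, $O(\eps^{-1}\log^4 n)$ rounds suffice to find a matching that is exactly stable (or popular) once an expected number of at most $\eps n$ vertices is removed. This also yields a deterministic NC approximation scheme.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $G=(A\cup B,E)$ be a bipartite graph on $n$ vertices, in which every vertex has a strict preference order on its neighbors. We call this a \emph{marriage instance}, and we call the vertices of $A$ and $B$ \emph{men} and \emph{women}. An edge \emph{blocks} a matching $M$ if each of its endpoints is unmatched or prefers this edge to its edge in $M$. A matching without blocking edges is \emph{stable}. Gale and Shapley~\cite{GS62} proved that stable matchings exist. Their algorithm returns the \emph{men-optimal} one, in which every man has the best partner that he has in any stable matching.

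G\"ardenfors~\cite{Gar75} introduced a weaker notion, based on voting. Given matchings $M$ and $N$, each vertex votes for the one in which it is better off, where being unmatched is the worst outcome. Let $\Delta(M,N)$ be the number of votes for $M$ minus the number of votes for $N$.

\begin{definition}
A matching $M$ is \emph{popular} if $\Delta(M,N)\ge0$ for all matchings $N$. A popular matching $M$ is \emph{dominant} if $\Delta(M,N)>0$ whenever $|N|>|M|$.
\end{definition}

Stable matchings are popular, and dominant matchings are popular matchings of maximum size. The latter are obtained from the stable matchings of an auxiliary graph~\cite{CK18,Kav14}. Cseh, Faenza, Kavitha, and Powers~\cite{CFKP} argued that stable matchings account for the known algorithms for popular matchings, and they showed that stable matchings also account for many hardness results. Here we go in the opposite direction: we use the elections behind popularity to obtain faster algorithms for stable matchings, and hence for popular matchings too.

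Our measure of speed is the number of \emph{rounds}. Each vertex knows only its own preferences, and in one round it may send $O(\log n)$ bits to each neighbor. This is the CONGEST model~\cite{Pel00}. The Gale--Shapley algorithm runs naturally in this model. However, only one man may be active at a time, and the algorithm needs $\Theta(n^2)$ rounds in the worst case~\cite{GS62,Ito78}.

The instance in Fig.~\ref{fig:example} illustrates our approach. It has two stable matchings. The men prefer $M_0=\{(a_1,b_1),(a_2,b_2)\}$ and the women prefer $M_1=\{(a_1,b_2),(a_2,b_1)\}$. Take any lottery over $M_0$ and $M_1$, and let the endpoints of an edge vote between this edge and the outcome of the lottery. In expectation their votes cancel. Now let the vote of a man count $1+\lambda$, for a small $\lambda>0$. Then the edges of $M_0$ do better than the edges of $M_1$, so moving probability towards successful edges leads to $M_0$. We show that a process of this kind finds the men-optimal stable matching in every instance, and that it does so quickly.

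\begin{figure}[ht]
\[
\begin{array}{l@{\qquad\qquad}l}
a_1:\ b_1\succ b_2 & b_1:\ a_2\succ a_1\\
a_2:\ b_2\succ b_1 & b_2:\ a_1\succ a_2
\end{array}
\]
\caption{An instance with two stable matchings. A small bias in the votes separates them.}
\label{fig:example}
\end{figure}

\subsection{Our problems, results, and techniques}

We study the following two questions.
\begin{enumerate}[(1)]
\item How many rounds are needed to find a stable, or a max-size popular, matching?
\item How many rounds are needed if a small fraction of the vertices may be removed from the instance?
\end{enumerate}
Our main result answers (1) up to logarithmic factors.

\begin{itemize}
\item[($\ast$)] \emph{The men-optimal stable matching and a dominant matching can be computed deterministically in $O(n\log^2n)$ rounds. Finding any stable or any popular matching requires $\Omega(n)$ rounds.}
\end{itemize}

To our knowledge, no bound of $o(n^2)$ rounds was known for general bipartite graphs. The upper bound also holds for the hospitals/residents problem. The lower bound is a simple argument on paths, and the upper bound is our contribution.

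The proof of $(\ast)$ has a structural part and an algorithmic part. Consider a nonnegative vector $x$ indexed by $E$, and give each man the voting weight $1+\lambda$, where $\lambda=\Theta(1/n)$. Informally, $x$ is an \emph{equilibrium} if no edge wins its election against $x$, and almost all of $x$ lies on edges that do not lose. The structural part says that the men-optimal stable matching consists exactly of the edges $e$ with $x_e>1/2$. It is crucial that this holds even when the elections are only accurate to within $\Theta(1/n)$. The algorithmic part says that a multiplicative update rule reaches accuracy $\gamma$ in a number of rounds that is nearly linear in $1/\gamma$.

For question (2) we show the following.

\begin{itemize}
\item[($\ast\ast$)] \emph{With $O(\log n)$ shared random bits, $O(\eps^{-1}\log^4n)$ rounds suffice to find a set $X$ of expected size at most $\eps n$ and a stable (or dominant) matching of $G-X$.}
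\end{itemize}

Here we use an unbiased equilibrium, which may be far from integral. We do not round it directly. We use it to shorten the preference lists so that about half of the edges disappear, and then we repeat.

\subsection{Background and related results}

Kipnis and Patt-Shamir~\cite{KP09} proved that stable matching needs $\Omega(\sqrt n/\log n)$ rounds even in graphs of diameter $O(\log n)$. They also gave an $O(n/\eps)$-round algorithm for a relaxation in which blocking pairs with a small gain are tolerated. When the lists are complete, the whole instance can be collected at one vertex in $O(n)$ rounds~\cite{OR15}. In a graph with bottlenecks, collecting the instance can take $\Omega(n^2)$ rounds.

Other distributed algorithms return matchings with few blocking edges. Flor\'een et al.~\cite{FKPS10} analyzed the truncated Gale--Shapley algorithm for lists of bounded length. For arbitrary lists, Ostrovsky and Rosenbaum~\cite{OR15} achieved at most $\eps|E|$ blocking edges in polylogarithmically many rounds, and Chang and Chatterjee~\cite{CC26} did so in constantly many rounds with shared randomness. For complete lists, $(\ast\ast)$ is a stronger guarantee, since a small set of vertices covers all blocking edges.

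In the parallel setting, stable marriage is complete for the class CC, which is conjectured not to lie in NC~\cite{CFL14,MS92}. Feder, Megiddo, and Plotkin~\cite{FMP00} solved it in $\tilde O(\sqrt{|E|})$ parallel time by an interior point method. Hu and Garg~\cite{HG19} gave NC algorithms for popular matchings with one-sided preferences.

Several of our tools come from earlier work. Votes against a fractional matching were introduced in~\cite{KMN11}. The self-duality expressed by Lemma~\ref{lem:identity} underlies the polyhedral study of stable matchings~\cite{RRV93} and of popular matchings~\cite{HK21}. Popularity with weighted voters was studied in~\cite{HC24}. The equilibrium that we compute is a logit equilibrium~\cite{MP95}, and our update rule is the entropy-regularized extragradient method~\cite{Kor76,Nem04}. Our convergence proof adapts that of Cen, Wei, and Chi~\cite{CWC21} to vectors that are not normalized. The shortening of lists in Section~\ref{sec:almost} is a robust form of the interval rounding of Teo and Sethuraman~\cite{TS98}.

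\paragraph{Organization of the paper.}
Section~\ref{sec:prelims} sets up the model and the votes. Section~\ref{sec:structure} proves the structural result, and Section~\ref{sec:algorithm} gives the algorithm. Section~\ref{sec:consequences} treats dominant matchings, capacities, and the lower bound. Section~\ref{sec:almost} proves $(\ast\ast)$.

\section{Preliminaries}
\label{sec:prelims}

We allow parallel edges, so each vertex $v$ has a strict order $\succ_v$ on the set $\delta(v)$ of its incident edges. In $e=(a,b)$, the vertex $a$ is always the man. We identify a matching $M$ with its incidence vector, and $V(M)$ is the set of vertices that it matches. For $x\in\mathbb R^E$, the \emph{load} of $v$ is $x(v)=\sum_{e\in\delta(v)}x_e$. A \emph{fractional matching} is a nonnegative vector with all loads at most~1. We use four ingredients.

\medskip
\noindent{\bf 1) The model.}
Each vertex knows its side, its own preferences, the number $n$, and a common upper bound $m=n^{O(1)}$ on $|E|$. At the end it outputs its matching edge, if it has one. The proofs of our upper bounds use $n$ only as an upper bound on $|A|$.

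\medskip
\noindent{\bf 2) Stable matchings.}
Every instance has a men-optimal stable matching, which we denote by $M_0$. All stable matchings of an instance match the same vertices. Both facts can be found in~\cite{GI89}, and they hold with parallel edges.

\medskip
\noindent{\bf 3) The graph $G'$.}
Replace each edge of $G$ by two parallel edges, one directed each way. Every vertex prefers its outgoing edges to its incoming edges, and it keeps its original order within both groups. Call the resulting instance $G'$.

\begin{theorem}[\cite{CK18,FKPZ19}]
\label{thm:gprime}
Forgetting the directions in a stable matching of $G'$ gives a dominant matching of $G$.
\end{theorem}

\noindent{\bf 4) Votes against a vector.}
Let $x\in\mathbb R^E_{\ge0}$. For $e\in\delta(v)$, let $P_v(e)=\sum_{f\succ_v e}x_f$ and define
\[
\vote_v(e,x)=1-2P_v(e)-x_e .
\]
If $x$ is a lottery over matchings, this is the expected vote of $v$ for $e$ against the outcome of the lottery. The intervals $[P_v(e),P_v(e)+x_e]$ tile $[0,x(v)]$ in the order of $v$'s list, and
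\begin{equation}
\label{eq:integral}
x_e\cdot\vote_v(e,x)=\int_{P_v(e)}^{P_v(e)+x_e}(1-2t)\,dt .
\end{equation}
For $e=(a,b)$ and $\lambda\ge0$, define
\[
\wt^\lambda_x(e)=(1+\lambda)\,\vote_a(e,x)+\vote_b(e,x),\qquad \wt_x=\wt^0_x .
\]
For a matching $M$, the function $\wt_M$ is the usual weight function of the theory of popular matchings~\cite{CFKP}. It equals 2 on blocking edges and is at most 0 elsewhere. In Fig.~\ref{fig:example} with $x=tM_0+(1-t)M_1$, it is easy to check that $\wt^\lambda_x$ equals $\lambda(1-t)$ on $M_0$ and $-\lambda t$ on $M_1$.

\begin{lemma}
\label{lem:identity}
For all $x,y\in\mathbb R^E_{\ge0}$ and $\lambda\ge0$:
\begin{enumerate}[(i)]
\item $\ip{y}{\wt_x}+\ip{x}{\wt_y}=\sum_v\big(x(v)+y(v)-2x(v)y(v)\big)$;
\item $\ip{x-y}{\wt^\lambda_x-\wt^\lambda_y}\le0$;
\item if $y$ is a fractional matching and $S$ is stable, then $\sum_v|y(v)-S(v)|\le\ip{S}{\wt_y}$.
\end{enumerate}
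\end{lemma}
\begin{proof}
Fix $v$ and expand $\sum_{e\in\delta(v)}\big(y_e\vote_v(e,x)+x_e\vote_v(e,y)\big)$. Every product $x_ey_f$ with $e,f\in\delta(v)$ has coefficient $-2$, so the sum equals $x(v)+y(v)-2x(v)y(v)$. Summing over $v$ gives (i). Applying the same formula to the pairs $(x,x)$, $(y,y)$, and $(x,y)$ gives
\[
\sum_{e\in\delta(v)}(x_e-y_e)\big(\vote_v(e,x)-\vote_v(e,y)\big)=-\big(x(v)-y(v)\big)^2,
\]
which implies (ii). For (iii), take $x=S$ in (i). The term of $v$ equals $|y(v)-S(v)|$, and $\ip{y}{\wt_S}\le0$. \qed
\end{proof}

\section{Finding the men-optimal matching in a biased election}
\label{sec:structure}

In this section we show that $M_0$ can be read off from any vector that is roughly in balance under biased votes.

\begin{definition}
\label{def:eq}
A vector $x\in\mathbb R^E_{\ge0}$ is a \emph{$(\lambda,\gamma)$-equilibrium} if
\begin{enumerate}[(a)]
\item $\wt^\lambda_x(e)\le\gamma$ for every edge $e$, and
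\item the sum of $x_e$ over the edges with $\wt^\lambda_x(e)<-\gamma$ is at most $\gamma$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{thm:structure}
Let $\lambda=1/(36n)$ and $\gamma=\lambda/20$, and let $x$ be a $(\lambda,\gamma)$-equilibrium. Then $x_e>1/2$ for all $e\in M_0$, and $x_e<1/4$ for all $e\notin M_0$.
\end{theorem}

Fix such an $x$. The bias is small, and we will deduce from this that no man does much better in $x$ than in $M_0$. The bias is also larger than the error $\gamma$, and we will deduce from this that no man does much worse. We begin with some simple bounds.

\begin{new-claim}
\label{clm:load}
Every load satisfies $x(v)\le1+\lambda$. Every edge satisfies $\wt_x(e)\le2\lambda$ and $\wt^\lambda_x(e)\ge-3$.
\end{new-claim}
\begin{proof}
Let $e=(a,b)$ be the last edge in $v$'s list with $\wt^\lambda_x(e)\ge-\gamma$. If there is none, then $x(v)\le\gamma$ by (b). Otherwise (b) gives $P_v(e)+x_e\ge x(v)-\gamma$, so
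\[
\wt_x(e)=2-2\big(P_a(e)+P_b(e)+x_e\big)\le2-2x(v)+2\gamma .
\]
Votes are at most 1, so $\wt_x(e)\ge\wt_x^\lambda(e)-\lambda\ge-\gamma-\lambda$. Hence $x(v)\le1+3\gamma/2+\lambda/2\le1+\lambda$.

It follows that every vote is at least $-1-2\lambda$. Thus every edge $f$ has $\wt_x(f)\le\gamma+\lambda(1+2\lambda)\le2\lambda$ and $\wt_x^\lambda(f)\ge-(2+\lambda)(1+2\lambda)\ge-3$. \qed
\end{proof}

\begin{new-claim}
\label{clm:rural}
Every matching $S$ satisfies $\sum_v|x(v)-S(v)|\le\frac16+\ip{x}{\wt_S}$.
\end{new-claim}
\begin{proof}
Apply Lemma~\ref{lem:identity}(i) with $y=S$. The term of a vertex $v\notin V(S)$ is $x(v)$. The term of $v\in V(S)$ is $1-x(v)$, which is at least $|1-x(v)|-2\lambda$ by Claim~\ref{clm:load}. Also $\ip{S}{\wt_x}\le2\lambda|S|$. So the left side is at most $6\lambda|S|+\ip{x}{\wt_S}$, and $6\lambda|S|\le6\lambda n=1/6$. \qed
\end{proof}

Taking $S=M_0$, we see that $x(a)\ge5/6$ for every man $a\in V(M_0)$, and that $x(a)\le1/6$ for every other man. For an edge $e=(a,b)\in M_0$, let
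\[
w_e=\sum_{f\prec_a e}x_f .
\]
Thus $x(a)=P_a(e)+x_e+w_e$, where $P_a(e)$ measures how much better $a$ does in $x$ than in $M_0$, and $w_e$ measures how much worse.

\begin{new-claim}
\label{clm:better}
Every $e=(a,b)\in M_0$ satisfies $P_a(e)\le1/12$ and $x_e+w_e\ge3/4$.
\end{new-claim}
\begin{proof}
Delete $e$ and all edges that $a$ ranks below $e$, and let $S$ be a stable matching of the remaining instance. If $a$ were matched in $S$, then no deleted edge would block $S$. So $S$ would be stable in $G$ and better for $a$ than $M_0$, which is impossible. Hence $a$ is unmatched in $S$.

Only deleted edges can block $S$ in $G$, so $\ip{x}{\wt_S}\le2(x_e+w_e)$. Let $r=\sum_{a'\in A\setminus\{a\}}|x(a')-S(a')|$. The men contribute $x(a)+r$ to the left side of Claim~\ref{clm:rural}. The sum of $x(v)-S(v)$ over $B$ equals the sum over $A$, so the women contribute at least $x(a)-r$. Therefore
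\[
2x(a)\le\tfrac16+2(x_e+w_e).
\]
This says that $P_a(e)\le1/12$. Since $x(a)\ge5/6$, we get $x_e+w_e\ge3/4$. \qed
\end{proof}

The next claim is the only place where the direction of the bias matters.

\begin{new-claim}
\label{clm:worse}
Let $W=\sum_{e\in M_0}w_e$. Then $W\le3/13$.
\end{new-claim}
\begin{proof}
Let $E^-$ be the set of edges $f$ whose man is matched in $M_0$ and prefers his edge in $M_0$ to $f$. Consider the change to $x$ in which every man moves his mass from $E^-$ to his edge in $M_0$. This change is the vector $d$ given by
\[
d_e=w_e\ \ (e\in M_0),\qquad d_f=-x_f\ \ (f\in E^-),\qquad d_f=0\ \ \text{otherwise}.
\]
It adds mass $W$ and removes mass $W$. By Definition~\ref{def:eq} and Claim~\ref{clm:load},
\begin{equation}
\label{eq:upper}
\ip{d}{\wt^\lambda_x}\le\gamma W+(\gamma W+3\gamma).
\end{equation}

We now bound the same quantity from below, one vertex at a time. A man who is unmatched in $M_0$ contributes nothing. Let $e=(a,b)\in M_0$ and $p=P_a(e)$. By \eqref{eq:integral},
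\[
\sum_{f\in\delta(a)}d_f\vote_a(f,x)=w_e(1-2p-x_e)-\int_{p+x_e}^{p+x_e+w_e}(1-2t)\,dt=w_e(x_e+w_e).
\]

For the women, we may subtract 1 from every vote, because $\sum_fd_f=0$. The shifted votes are nonpositive, so every edge with $d_f\le0$ makes a nonnegative contribution. In particular, a woman who is unmatched in $M_0$ contributes at least 0. Let $e=(a,b)\in M_0$ and $c_e=P_b(e)$. Since $M_0$ is stable, all edges that $b$ prefers to $e$ lie in $E^-$. Keeping only these edges and $e$ itself, we get
\[
\sum_{f\in\delta(b)}d_f\big(\vote_b(f,x)-1\big)\ge\int_0^{c_e}2t\,dt-w_e(2c_e+x_e)=c_e^2-2w_ec_e-w_ex_e .
\]

Add the contributions, with weight $1+\lambda$ for the men. The unbiased terms form a square:
\[
\ip{d}{\wt^\lambda_x}\ \ge\ \sum_{e\in M_0}\Big((w_e-c_e)^2+\lambda\,w_e(x_e+w_e)\Big)\ \ge\ \tfrac34\lambda W\ =\ 15\gamma W .
\]
The second inequality uses Claim~\ref{clm:better}. Together with \eqref{eq:upper}, this gives $13\gamma W\le3\gamma$. \qed
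\end{proof}

We can now finish the proof of Theorem~\ref{thm:structure}. For $e\in M_0$, Claims~\ref{clm:better} and~\ref{clm:worse} give $x_e\ge3/4-3/13>1/2$. Let $f\notin M_0$. If the man of $f$ is unmatched in $M_0$, then $x_f\le1/6$. Otherwise $x_f\le1/12$ or $x_f\le3/13$, according to whether he ranks $f$ above or below his edge in $M_0$. In all cases $x_f<1/4$. \qed

\section{Finding an equilibrium}
\label{sec:algorithm}

By Theorem~\ref{thm:structure}, it remains to solve the following problem in few rounds.

\begin{pr}
\inp A marriage instance, a bias $\lambda\in[0,1/36]$, and accuracies $\gamma,\kappa\in[n^{-O(1)},1/10]$.\\
\find A nonnegative vector within $\ell_1$-distance $\kappa$ of a $(\lambda,\gamma)$-equilibrium.
\end{pr}

Set
\[
\tau=\frac{\gamma}{\lceil\ln(3m/\gamma)\rceil},\qquad\eta=\frac1{100},\qquad\theta=\eta\tau .
\]
Both endpoints of each edge $e$ store a score $\sigma_e$, which is initially 0. The scores represent the vector $x$ with $x_e=\exp(\sigma_e)/m$. One iteration consists of two elections.
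\begin{enumerate}
\item \emph{Trial step.} Set $\sigma'_e=(1-\theta)\sigma_e+\eta\,\wt^\lambda_x(e)$, and let $x'$ be the vector represented by $\sigma'$.
\item \emph{Actual step.} Set $\sigma^+_e=(1-\theta)\sigma_e+\eta\,\wt^\lambda_{x'}(e)$, and let $x^+$ be the vector represented by $\sigma^+$. The next iteration starts from $\sigma^+$.
\end{enumerate}
A vertex computes its votes from the scores of its own edges. So each election takes one round, in which the endpoints of every edge exchange their votes.

To account for rounding, we let the two steps use any vectors $h$ and $h'$ that are within $\xi\le1/100$ of $\wt^\lambda_x$ and $\wt^\lambda_{x'}$ in every coordinate. The value of $\xi$ is fixed below. When all loads are at most 3, all votes lie in $[-5,1]$, and so the entries of these vectors lie in $[-11,3]$.

\begin{new-claim}
\label{clm:invariant}
If all loads of $x$ are at most 3, then so are all loads of $x'$ and $x^+$.
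\end{new-claim}
\begin{proof}
Let $z_e=x_e^{1-\theta}m^{-\theta}$, so that $x'_e=z_e\exp(\eta h_e)$ and $x^+_e=z_e\exp(\eta h'_e)$. The weighted AM--GM inequality gives $z_e\le(1-\theta)x_e+\theta/m$. Hence the loads of $z$ are at most 3, and $x_e\ge z_e-\theta/m$. Also $x'\ge0.89z$, because $h\ge-11$.

Fix $v$. For $e\in\delta(v)$, let $p_e$ be the midpoint of the interval of $e$ in the tiling of $[0,z(v)]$ defined by $z$. In the tilings defined by $x$ and by $x'$, the corresponding midpoint is at least $0.89p_e-\theta$. A vote equals 1 minus twice the midpoint. Therefore both $h_e$ and $h'_e$ are at most
\[
2+\lambda+\xi+2\theta-1.78p_e\ \le\ 2.1-1.7p_e .
\]
The function $t\mapsto\exp(\eta(2.1-1.7t))$ is convex, so its value at a midpoint is at most its average over the interval. Using $e^s\le1+s+s^2$ for $|s|\le1$, we find that $x'(v)$ and $x^+(v)$ are at most
\[
\int_0^3\exp\big(\eta(2.1-1.7t)\big)\,dt\ \le\ 3-1.35\eta+27\eta^2\ \le\ 3 .
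\]
This proves the claim. \qed
\end{proof}

The initial loads are at most 1, so all loads stay at most 3 throughout.

\begin{new-claim}
\label{clm:fixed}
There is a positive vector $x^*$ with loads at most 3 such that $\wt^\lambda_{x^*}(e)=\tau\ln(mx^*_e)$ for all $e$. It is a $(\lambda,\gamma)$-equilibrium.
\end{new-claim}
\begin{proof}
Let $K$ be the set of vectors with all loads at most 3 and all entries at least $\exp(-11/\tau)/m$. This set is nonempty, compact, and convex. The exact trial step $x\mapsto x'$ is continuous. It maps $K$ to itself, by Claim~\ref{clm:invariant} and because $(1-\theta)(-11/\tau)-11\eta=-11/\tau$. By Brouwer's theorem it has a fixed point $x^*$, and this point satisfies the stated equation.

Condition (a) holds because $\tau\ln(3m)\le\gamma$. If $\wt^\lambda_{x^*}(e)<-\gamma$, then $x^*_e<\exp(-\gamma/\tau)/m\le\gamma/m$. This gives (b). \qed
\end{proof}

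We measure progress by the divergence
\[
\KL(u,y)=\sum_e\big(u_e\ln(u_e/y_e)-u_e+y_e\big)\ \ge\ 0
\]
between positive vectors. We need two standard facts. The first is the identity
\begin{equation}
\label{eq:three}
\ip{\ln y-\ln z}{y-u}=\KL(u,y)+\KL(y,z)-\KL(u,z),
\end{equation}
which follows by expanding the definition. For the second, note that $t\ln t-t+1\ge(\sqrt t-1)^2$ for $t>0$, so $\KL(u,y)\ge\sum_e(\sqrt{u_e}-\sqrt{y_e})^2$. The Cauchy--Schwarz inequality then gives
\begin{equation}
\label{eq:pinsker}
\|u-y\|_1^2\le2\big(\|u\|_1+\|y\|_1\big)\,\KL(u,y).
\end{equation}

\begin{lemma}
\label{lem:contract}
Every iteration satisfies $\KL(x^*,x^+)\le(1-\theta)\KL(x^*,x)+m\xi$.
\end{lemma}
\begin{proof}
The actual step and the equation for $x^*$ give
\[
\ln x^+-(1-\theta)\ln x-\theta\ln x^*=\eta\big(h'-\wt^\lambda_{x^*}\big).
\]
Take the inner product with $x'-x^*$. By Lemma~\ref{lem:identity}(ii), the right side becomes at most $\eta\xi\|x'-x^*\|_1\le3\eta m\xi$. On the left, write the vector as
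\[
(1-\theta)(\ln x'-\ln x)+\theta(\ln x'-\ln x^*)-(\ln x'-\ln x^+)
\]
and apply \eqref{eq:three} to each of the three terms. The terms $\KL(x^*,x')$ cancel. After dropping $\theta\,\KL(x',x^*)\ge0$, we obtain
\begin{equation}
\label{eq:step}
\KL(x^*,x^+)\le(1-\theta)\KL(x^*,x)-(1-\theta)\KL(x',x)+\KL(x',x^+)+3\eta m\xi .
\end{equation}

It remains to bound $\KL(x',x^+)$. Let $t_e=\ln(x^+_e/x'_e)=\eta(h'_e-h_e)$. Since $|t_e|\le1$,
\[
\KL(x',x^+)=\sum_ex'_e\big(e^{t_e}-1-t_e\big)\le\eta^2\sum_ex'_e(h'_e-h_e)^2 .
\]
Let $D_v=\sum_{e\in\delta(v)}|x'_e-x_e|$. A vote of $v$ changes by at most $2D_v$ between $x$ and $x'$. So $|h'_e-h_e|\le3D_a+3D_b+2\xi$ for $e=(a,b)$, and
\[
(h'_e-h_e)^2\le27\big(D_a^2+D_b^2\big)+12\xi^2 .
\]
Apply \eqref{eq:pinsker} to the restrictions of $x'$ and $x$ to $\delta(v)$, and sum over $v$. Every edge is counted twice, so $\sum_vD_v^2\le24\,\KL(x',x)$. Since the loads of $x'$ are at most 3,
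\[
\KL(x',x^+)\le\eta^2\Big(81\sum_vD_v^2+36m\xi^2\Big)\le0.2\,\KL(x',x)+36\eta^2m\xi^2 .
\]
Substituting this into \eqref{eq:step} proves the lemma. \qed
\end{proof}

\begin{lemma}
\label{lem:solve}
In $O(\gamma^{-1}\log^2n)$ rounds, the vertices can deterministically compute a vector $x\ge0$ with $\|x-x^*\|_1\le\kappa$. Each entry $x_e$ has $O(\log n)$ bits and is known to both endpoints of $e$.
\end{lemma}
\begin{proof}
Initially $\KL(x^*,x)\le3m\ln(3m)+1$. By Lemma~\ref{lem:contract}, after $T$ iterations
\[
\KL(x^*,x)\le e^{-\theta T}\big(3m\ln(3m)+1\big)+m\xi/\theta .
\]
With $\xi=\kappa^2\theta/(96m^2)$ and a suitable $T=O(\theta^{-1}\log(m/\kappa))=O(\gamma^{-1}\log^2n)$, this is at most $\kappa^2/(48m)$. Both vectors have $\ell_1$-norm at most $3m$, so \eqref{eq:pinsker} gives $\|x-x^*\|_1\le\kappa/2$. Finally, round each entry down with error at most $\kappa/(2m)$.

We check the message size. Votes are sent with error at most $\xi/8$. Both endpoints round each new score in the same way, to a multiple of a fixed unit between $\eta\xi/8$ and $\eta\xi/4$. The combined effect is an error of at most $\xi$ in $h$ and $h'$, as we assumed. The scores stay in $[-11/\tau,3/\tau]$. Since $1/\xi$ and $1/\tau$ are polynomial in $n$, all numbers have $O(\log n)$ bits. \qed
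\end{proof}

Run this algorithm with $\lambda=1/(36n)$, $\gamma=\lambda/20$, and $\kappa=1/10$, and output the edges with $x_e>3/8$. By Claim~\ref{clm:fixed} and Theorem~\ref{thm:structure}, these are exactly the edges of $M_0$. This proves our main theorem.

\begin{theorem}
\label{thm:main}
The men-optimal stable matching of a marriage instance on $n$ vertices can be computed deterministically in $O(n\log^2n)$ rounds with messages of $O(\log n)$ bits.
\end{theorem}

The algorithm needs no identifiers and no coordinator, and no vertex sends anything other than its votes.

\section{Consequences for popular matchings and a lower bound}
\label{sec:consequences}

\subsection{Dominant matchings and capacities}

The graph $G'$ has the same vertices as $G$, and each edge of $G$ can carry the messages of its two copies. So Theorems~\ref{thm:gprime} and~\ref{thm:main} give the following.

\begin{theorem}
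\label{thm:dominant}
A dominant matching, and hence a max-size popular matching, can be computed deterministically in $O(n\log^2n)$ rounds.
\end{theorem}

In the hospitals/residents problem, each $b\in B$ is a hospital with a capacity $q_b\le n$. Replace $b$ by $q_b$ seats, each with the preferences of $b$, and let every resident rank these seats consecutively in a fixed order. The men-optimal stable matching of the new instance gives the resident-optimal stable assignment~\cite{GI89}. The new instance has at most $n$ men and at most $n^3$ edges, so the analysis above applies to it.

Hospital $b$ stores the scores of all edges to its seats. In each election, it sends to each resident $a$ the sum of $x$ over the edges between $a$ and these seats. The resident replies with the sum of $x$ over the hospitals that he prefers to $b$. From this one number, $b$ computes the votes of $a$ on all its seats. Thus an election takes two rounds.

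\begin{corollary}
The resident-optimal stable assignment in an instance with $n$ residents and hospitals can be computed deterministically in $O(n\log^2n)$ rounds.
\end{corollary}

\subsection{A linear lower bound}

For stable matchings, the bound below is the familiar parity argument on a path. To extend it to popular matchings, we add vertices that stay unmatched, as in~\cite{CFKP}.

\begin{theorem}
\label{thm:lower}
Any algorithm that finds a stable matching, or any algorithm that finds a popular matching, with probability more than $1/2$ on every instance needs $\Omega(n)$ rounds. This holds even with unbounded messages and shared randomness.
\end{theorem}
\begin{proof}
Take a path $u_1,\dots,u_k$ with $k\ge6$ even, whose odd vertices are the men. Give each man $a$ two private neighbors $a'\succ a''$ at the end of his list. Then $n=2k$. In the first instance, each path vertex prefers its left neighbor to its right neighbor. The second instance differs only in that $u_2$ prefers $u_3$ to $u_1$. Every stable matching pairs $u_{k-1}$ with $u_k$ in the first instance, and with $u_{k-2}$ in the second.

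We claim that in both instances every popular matching $M$ is stable. No vertex $a''$ is matched in $M$, since moving $a$ from $a''$ to $a'$ would win by two votes to one. Suppose that $(a,b)$ blocks $M$. Match $a$ with $b$, and if $b$ had a partner $c$, match $c$ with $c''$. The votes of $c$ and $c''$ cancel. Both $a$ and $b$ vote for the change, and only the former partner of $a$ can vote against it. This contradicts the popularity of $M$.

In fewer than $k-3$ rounds, the output of $u_{k-1}$ has the same distribution in the two instances. So it is wrong with probability at least $1/2$ in one of them. \qed
\end{proof}

\section{Finding a stable matching after removing few vertices}
\label{sec:almost}

We now turn to question (2).

\begin{pr}
\inp A marriage instance $G$ and $\eps\in[1/n,1]$.\\
\find A set $X$ of at most $\eps n$ vertices and a stable matching of $G-X$.
\end{pr}

\begin{theorem}
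\label{thm:almost}
With $O(\log n)$ shared random bits, $O(\eps^{-1}\log^4n)$ rounds suffice to compute a set $X$ with $\mathbb E|X|\le\eps n$ and a stable matching of $G-X$. A deterministic PRAM with $O(m)$ processors achieves $|X|\le\eps n$ in time $\eps^{-1}\log^{O(1)}n$. Both statements also hold with ``dominant'' in place of ``stable''.
\end{theorem}

\subsection{Shortening the lists}

Let $H$ be a subgraph of $G$, and let $V^*(H)$ be the set of vertices that the stable matchings of $H$ match. Apply Lemma~\ref{lem:solve} to $H$ with $\lambda=0$ and $\kappa=\gamma/100$, and let $x$ be the result. For $e=(a,b)$, put
\[
s_e=-\wt_x(e)/2=P_a(e)+P_b(e)+x_e-1 .
\]
The equilibrium $x^*$ has $\|x^*\|_1\le3n$ and $|\wt_{x^*}|\le10$. So Definition~\ref{def:eq} gives $\sum_ex^*_e|\wt_{x^*}(e)|\le3\gamma n+10\gamma\le13\gamma n$. Passing from $x^*$ to $x$ changes each weight by at most $4\kappa$. Therefore
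\begin{equation}
\label{eq:approx}
s_e\ge-\gamma\ \text{ for all }e,\qquad\|x\|_1\le4n,\qquad\sum_ex_e|s_e|\le7\gamma n .
\end{equation}

For $j\in\{0,\dots,5\}$, define a subgraph $H_j$ as follows. A man $a$ drops every edge $e$ with $P_a(e)\ge(j+1)/6$, and a woman $b$ drops every edge $e$ with $P_b(e)\ge1-j/6$. The graph $H_j$ consists of the edges that neither endpoint drops. Each vertex drops a suffix of its list. Let $R_j$ be the set of vertices that drop at least one edge.

\begin{lemma}
\label{lem:shorten}
The graphs $H_j$ have the following properties.
\begin{enumerate}[(i)]
\item $\frac16\sum_j|E(H_j)|\le\frac12|E(H)|+4n$.
\item For each $j$, at most $6000\gamma n$ vertices of $R_j\cup V^*(H)$ lie outside $V^*(H_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The edge $e=(a,b)$ lies in $H_j$ exactly when $6P_a(e)-1<j<6-6P_b(e)$. This interval has length $1+6(x_e-s_e)\le2+6x_e$, so it contains at most $3+6x_e$ integers. Summing over $e$ proves (i).

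For (ii), we stretch the part of $x$ that lies in the window $[j/6,(j+1)/6]$ into a fractional matching of $H_j$. Let $\varphi:\mathbb R\to[0,1]$ be 0 to the left of this window and 1 to its right. Inside the window, let $\varphi'$ rise linearly from 0 to 12 at the midpoint, and then fall linearly to 0. So $\varphi$ is 12-Lipschitz and $\varphi'$ is 144-Lipschitz. For $e=(a,b)$, define
\begin{align*}
x^A_e&=\varphi\big(P_a(e)+x_e\big)-\varphi\big(P_a(e)\big),\\
x^B_e&=\varphi\big(1-P_b(e)\big)-\varphi\big(1-P_b(e)-x_e\big),
\end{align*}
and let $y_e=\min(x^A_e,x^B_e)$. The two numbers are integrals of $\varphi'$ over intervals of length $x_e$ that differ by a shift of $s_e$. Hence by \eqref{eq:approx},
\[
\Lambda:=\sum_e|x^A_e-x^B_e|\le144\sum_ex_e|s_e|\le1008\gamma n .
\]
Let $\ell_a=x^A(a)-y(a)$ for men and $\ell_b=x^B(b)-y(b)$ for women. These numbers are nonnegative, and their sum is $\Lambda$.

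The sums of $x^A$ along a man's list and of $x^B$ along a woman's list telescope. Thus $x^A(a)\le1$ and $x^B(b)\le1$, so $y$ is a fractional matching. If $a$ drops $e$, then $x^A_e=0$ and $x^A(a)=1$. The same holds for women and $x^B$. So $y$ is supported on $H_j$, and $y(v)=1-\ell_v$ for every $v\in R_j$.

By telescoping again, every edge $e=(a,b)$ of $H$ satisfies
\[
\sum_{f\succeq_ae}y_f+\sum_{f\succ_be}y_f\ \ge\ \varphi\big(P_a(e)+x_e\big)+1-\varphi\big(1-P_b(e)\big)-\ell_a-\ell_b .
\]
Since $P_a(e)+x_e\ge1-P_b(e)-\gamma$, the right side is at least $1-12\gamma-\ell_a-\ell_b$. That is, $\wt_y(e)\le24\gamma+2\ell_a+2\ell_b$. So every matching $N$ of $H$ has $\ip{N}{\wt_y}\le24\gamma n+2\Lambda$.

Let $S$ and $S_j$ be stable matchings of $H$ and $H_j$. By Lemma~\ref{lem:identity}(iii), applied in $H$ and in $H_j$, each of the sums $\sum_v|y(v)-S(v)|$ and $\sum_v|y(v)-S_j(v)|$ is at most $24\gamma n+2\Lambda$. Every vertex $v$ counted in (ii) satisfies
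\[
|y(v)-S(v)|+|y(v)-S_j(v)|+\ell_v\ge1 .
\]
So there are at most $48\gamma n+5\Lambda\le6000\gamma n$ such vertices. \qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:almost}}

Let $L=\lceil\log_2(m+1)\rceil$ and $\gamma=\eps/(12000L)$. Start with $G_0=G$. For $i=0,\dots,L-1$, apply the construction above to $H=G_i$ with a shared, uniformly random $j$. Let $G_{i+1}=H_j$ and $R^{(i)}=R_j$. By Lemma~\ref{lem:shorten}(i), $\mathbb E|E(G_L)|\le m/2^L+8n\le9n$.

The graph $G_L$ is sparse, so we can finish by truncating the Gale--Shapley algorithm, as in~\cite{FKPS10}. Call a man \emph{active} if he is unmatched and has an edge of $G_L$ along which he has not yet proposed. Run $T=\lceil54/\eps\rceil$ steps, in each of which all active men propose. Let $M$ be the resulting matching, and let $Y$ be the set of men who are still active.

The number of active men never increases, and each edge carries at most one proposal. Hence $|Y|\le|E(G_L)|/T$. Every edge of $G_L$ that blocks $M$ has its man in $Y$. So Lemma~\ref{lem:identity}(iii), with $y=M$, gives $|V^*(G_L)\setminus V(M)|\le2|Y|$. We output $M$ and
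\[
X=\big(Y\cup R^{(0)}\cup\dots\cup R^{(L-1)}\big)\setminus V(M).
\]

The matching $M$ is stable in $G-X$. Indeed, let $e$ be an edge of $G-X$. If $e$ lies in $G_L$, then it does not block $M$, because $Y\subseteq X$. Otherwise some endpoint $v$ dropped $e$ at some stage. Since $v\notin X$, it is matched in $M$. Its edge in $M$ was never dropped, so $v$ prefers this edge to $e$.

To bound $|X|$, consider $v\in X\cap R^{(i)}$. Either $v\notin V^*(G_{i+1})$, or $v\in V^*(G_k)\setminus V^*(G_{k+1})$ for some $k>i$, or $v\in V^*(G_L)\setminus V(M)$. In the first two cases, $v$ is counted by Lemma~\ref{lem:shorten}(ii) at one of the $L$ stages. Therefore
\[
\mathbb E|X|\le6000\gamma nL+3\,\mathbb E|Y|\le\frac{\eps n}2+\frac{27n}T\le\eps n .
\]
Each stage takes $O(\gamma^{-1}\log^2n)=O(\eps^{-1}\log^3n)$ rounds, which gives the stated total. The random choices need $O(\log n)$ bits in expectation, and a fixed budget of $O(\log n)$ bits suffices: draw one integer with $\lceil L\log_26\rceil$ bits plus $O(\log n)$ extra bits, and use its last $L$ digits in base 6. These digits are within statistical distance $1/n^3$ of uniform. The resulting additive error in $\mathbb E|X|$ is absorbed by running the algorithm with $\eps/2$.

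On a PRAM, one round consists of prefix sums along the lists and arithmetic on $O(\log n)$-bit numbers. This takes polylogarithmic time with $O(m)$ processors. At each stage we choose the $j$ that minimizes $|E(H_j)|$, and then all the bounds hold without expectations.

Finally, run the algorithm on $G'$. Since $G'-X=(G-X)'$, Theorem~\ref{thm:gprime} turns its output into a dominant matching of $G-X$. \qed

\subsubsection{Conclusions and an open problem}
We showed that the men-optimal stable matching is the rounding of every approximate equilibrium of a slightly biased election. This gives deterministic $O(n\log^2n)$-round algorithms for stable matchings and for max-size popular matchings, and no algorithm can use $o(n)$ rounds on all graphs. Our lower bound uses a graph of large diameter, so we have not determined the complexity in graphs of small diameter. There, a gap remains between Theorem~\ref{thm:main} and the $\Omega(\sqrt n/\log n)$ bound of~\cite{KP09}. It is an open problem to close it.

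\end{document}
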